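\documentclass[a4paper,12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\HH{{\bf H}}
\def\e{{\varepsilon}}
\def\K{{\cal K}}
\def\LL{{\cal L}}
\def\E{{\cal E}}
\def\wt{\widetilde}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{Def}{Definition}[section]

\title{The critical exponent for semilinear\\
Klein--Gordon systems with and without\\
the scale invariant damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
For semilinear Klein--Gordon equations in at most three space dimensions,
the Fujita exponent separates small data blow-up from global existence.
The threshold in higher dimensions has been unknown. We show that:
(I) for systems with a $C^{1,p-1}$ nonlinearity of order $p$, the critical exponent
in every dimension $n\ge4$ is the Strauss exponent of dimension $n+3$,
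which exceeds the Fujita exponent;
(II) with a scale invariant damping of any strength,
it is the root of an explicit quadratic equation;
(III) for undamped equations with homogeneous nonlinearities of power type,
global existence above the Fujita exponent holds for $n=4$ and fails for every $n\ge5$.
\end{abstract}

\section{Introduction}
\par\quad
Our subject is the Cauchy problem
\begin{equation}
\label{IVP}
\left\{
\begin{array}{l}
\displaystyle u_{tt}-\Delta u+\frac{\mu}{1+t}u_t+u=F(u)
\quad\mbox{in}\ \R^n\times[0,\infty),\\
u(x,0)=\e f(x),\quad u_t(x,0)=\e g(x).
\end{array}
\right.
\end{equation}
Here $\mu\ge0$, the unknown takes values in $\R^N$, the data $f,g$ belong to $C_0^\infty$,
and $\e>0$ is small. The nonlinearity $F\in C^1(\R^N,\R^N)$ is of order $p\in(1,2]$
in the sense that
\begin{equation}
\label{order}
F(0)=0,\quad F'(0)=0,\quad |F'(a)-F'(b)|\le C|a-b|^{p-1}\quad(a,b\in\R^N).
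\end{equation}
Examples are $|u|^p$, $|u|^{p-1}u$, $i|u|^{p-1}u$, and coupled systems built from such terms.

Two numbers recur in problems of this kind.
One is the Fujita exponent $p_F(n):=1+2/n$.
The other is the Strauss exponent $p_0(n)$, the positive zero of
\[
\gamma(p,n):=2+(n+1)p-(n-1)p^2.
\]
They compete when the mass term $u$ is removed from (\ref{IVP}) and $F(u)=|u|^p$.
For that equation the Fujita exponent was once expected to be critical whenever $\mu>1$.
Lai, Takamura and Wakasa \cite{LTW} showed otherwise, by proving blow-up for
$p_F(n)\le p<p_0(n+2\mu)$.
Ikeda and Sobajima \cite{IS} extended the range to $p_0(n+\mu)$.
This led to the formula $\max\{p_F(n),p_0(n+\mu)\}$ for the critical exponent;
see Li and Yin \cite{LY} for work on the existence side.

With the mass term, the linear theory points to the Fujita exponent for every $\mu$.
Linear solutions decay like $t^{-(n+\mu)/2}$, so $|u|^{p-1}$ is integrable in time
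exactly when $p>p_F(n+\mu)$. Let us review the basic case $\mu=0$.
Strauss \cite{St} obtained small data scattering for $p>p_0(n+1)$.
For $n\le3$, Lindblad and Sogge \cite{LS} proved global existence for $p>p_F(n)$,
and Keel and Tao \cite{KT} showed that this is sharp,
by constructing non-Hamiltonian nonlinearities for which small solutions blow up.
Keel and Tao also suggested that blow-up might occur beyond $p_F(n)$ in large dimensions.
For $n\ge4$, the widest range of scattering known to us is that of Hayashi and Naumkin \cite{HN},
namely $p>1+4/(n+2)$ for the pure power, and we know of no blow-up result above $p_F(n)$.
The table compares these results with ours.
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
$\mu=0$ & global existence & blow-up\\
\hline
$n\le3$, \cite{LS,KT} & $p>p_F(n)$ & $p\le p_F(n)$\\
\hline
$n\ge4$, \cite{HN} & $p>1+4/(n+2)$ & \\
\hline
$n\ge4$, this paper & $p>p_0(n+3)$ & $p<p_0(n+3)$\\
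\hline
\end{tabular}
\end{center}
Now $p_0(n+3)>p_F(n)$ holds precisely for $n\ge4$.
Thus the phenomenon found in \cite{LTW} also occurs for the Klein--Gordon equation,
and it begins in the first dimension not covered by \cite{LS}.

The new exponent has a simple explanation. At time $t\sim R$ a solution has size $R^{-n/2}$.
To drive a wave at rest, the nonlinearity must change the phase $\sqrt{t^2-|x|^2}$
of the solution into $t$. This takes about $R$ oscillations,
which cost a factor $R^{-p}$ under (\ref{order}).
Acting for a time $R$, such a source leaves behind a standing wave of width $R$
and amplitude $R^{1-p-np/2}$. This wave survives until $t\sim R^2$.
It is therefore nonlinear if $(p-1)(np/2+p-1)<2$, that is, if $p<p_0(n+3)$.

For existence, we combine the $L^{r'}$--$L^r$ iteration of Strauss \cite{St}
with the hyperboloids and Lorentz vector fields of Klainerman \cite{Kl}.
In these coordinates the equation has a scale invariant damping even when $\mu=0$.
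The key step is a Lorentz invariant decay estimate between two hyperboloids.
For blow-up, we construct the nonlinearity along the image of a given wave.
This idea is due to Tao \cite{Tao}, who used it for supercritical wave systems.
The last step uses the test function method of Zhang \cite{Z}.

Section 2 contains the statements, and Section 3 the linear estimates.
Global existence is proved in Section 4.
Section 5 shows that a standing wave of sufficient size causes blow-up.
Such waves are produced in Section 6 for the class (\ref{order}),
and in Section 7 for nonlinearities of power type.

\section{Main Result}
\par\quad
We work with the following solutions.
\begin{Def}
Let $f,g$ be supported in $|x|\le R_0$. An energy solution of (\ref{IVP}) on $[0,T)$
is a function
\[
u\in C([0,T),H^1(\R^n))\cap C^1([0,T),L^2(\R^n)),
\]
supported in $|x|\le t+R_0$, which takes the initial values
and satisfies the equation in the sense of distributions.
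It scatters if $T=\infty$ and there is a solution $w_+$ of $w_{tt}-\Delta w+w=0$
such that $(1+t)^{\mu/2}u-w_+$ tends to zero in the energy norm.
\end{Def}

Let $p_*(n,\mu)$ be the positive zero of
\[
\gamma_\mu(p,n):=\gamma(p,n+3)-\mu(p^2-1)=2+\mu+(n+4)p-(n+2+\mu)p^2.
\]
Then $p_*(n,0)=p_0(n+3)$ and $1<p_*(n,\mu)<1+4/(n+2)$.

\begin{thm}
\label{thm:global}
Let $n\ge4$, $\mu\ge0$ and $p_*(n,\mu)<p\le1+4/n$.
Let $N\ge1$ and let $F$ satisfy (\ref{order}).
Then there is $\e_0>0$ such that, for $0<\e\le\e_0$,
problem (\ref{IVP}) has a unique global energy solution, and this solution scatters.
The number $\e_0$ depends on $f,g$ only through $R_0$
and a bound for finitely many of their derivatives.
\end{thm}

\begin{thm}
\label{thm:blowup}
Let $n\ge4$, $\mu\ge0$, $1<p<p_*(n,\mu)$ and $\beta>4p(p-1)/\gamma_\mu(p,n)$.
Then there exist $N$, a nonlinearity $F$ satisfying (\ref{order}),
data $f,g\in C_0^\infty$ and a sequence $\e_k\to0$ such that
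every energy solution of (\ref{IVP}) on $[0,T)$ with $\e=\e_k$ has $T\le\e_k^{-\beta}$.
\end{thm}

The nonlinearity in Theorem \ref{thm:blowup} oscillates rapidly near the origin.
The next theorem shows that the Fujita exponent also fails without such oscillation.
We say that $F$ is of {\em power type} if each component of $F$ is a finite sum of terms $G(Bu)$,
where $B:\R^N\to\R^k$ is linear and $G\in C^\infty(\R^k\setminus\{0\})$
is positively homogeneous of degree $p$. Such an $F$ satisfies (\ref{order}).

\begin{thm}
\label{thm:power}
Let $\mu=0$.
\begin{itemize}
\item[(i)] If $n=4$ and $p_F(4)<p\le2$, the conclusion of Theorem \ref{thm:global}
holds for every $F$ of power type.
\item[(ii)] Let $n\ge5$, $p\ge p_F(n)$ and $(n+2)p(p-1)<4$.
Then there exist $N$, an $F$ of power type, and a bounded family
$(f_\e,g_\e)$ in $C_0^\infty$ supported in the unit ball, such that for all small $\e$
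the data $\e(f_\e,g_\e)$ admit no global energy solution.
\end{itemize}
\end{thm}

\begin{rem}
We have the identity
\begin{equation}
\label{identity}
\gamma_\mu(p,n)=(p-1)(n-2p)-(p+1)\{(n+\mu)(p-1)-2\}.
\end{equation}
Its value at $p=p_F(n+\mu)$ is positive for $n\ge4$.
So the critical exponent $p_*(n,\mu)$ of the class (\ref{order}) always exceeds $p_F(n+\mu)$.
The range in Theorem \ref{thm:power} (ii) contains exponents above $p_F(n)$
because $(n+2)^2<2n^2$ for $n\ge5$.
\end{rem}

\begin{rem}
For $F=\pm|u|^{p-1}u$ and $\mu=0$, small solutions are global by conservation of energy,
and the content of our results is scattering.
For compactly supported data, they lower the exponent $1+4/(n+2)$ to $p_0(n+3)$.
In four dimensions they reach every $p>p_F(4)$ up to $2$.
\end{rem}

\begin{rem}
The number $N$ in the blow-up results depends on $p$,
and we claim no blow-up for a single equation.
We do not decide the case $p=p_*(n,\mu)$.
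For power type nonlinearities with $n\ge5$, a gap remains between
Theorem \ref{thm:power} (ii) and Theorem \ref{thm:global}.
\end{rem}

\section{Linear estimates}
\par\quad
Put $\K:=\partial_t^2-\Delta+1$, and let $\E$ be its retarded fundamental solution.
Solutions of $\K w=0$ are called free waves.
The Liouville transform $u=\kappa w$ turns (\ref{IVP}) into
\begin{equation}
\label{liouville}
\K w+mw=\wt F(w):=\kappa^{-1}F(\kappa w),\qquad
\kappa:=(1+t)^{-\mu/2},\quad m:=\frac{\mu(2-\mu)}{4(1+t)^2}.
\end{equation}

We use Strichartz' estimate \cite{Str}, interpolated with the energy estimate.
Let $2\le r\le2(n+2)/n$ and $2/\ell=n(1/2-1/r)$.
If $\K w=G_1+G_2$ with data $(w_0,w_1)$, then
\begin{equation}
\label{strichartz}
\begin{array}{l}
\|w\|_{L^\ell L^r}+\|(w,w_t)\|_{L^\infty(H^{1/2}\times H^{-1/2})}\\
\qquad\le C\left(\|(w_0,w_1)\|_{H^{1/2}\times H^{-1/2}}
+\|G_1\|_{L^{\ell'}L^{r'}}+\|G_2\|_{L^1L^2}\right).
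\end{array}
\end{equation}
Since $m$ is integrable, Gronwall's inequality gives the same estimate for $\K+m$.
Energy solutions are locally bounded in time with values in $L^{p+1}$.
Hence, for $p\le1+4/n$, their uniqueness follows from (\ref{strichartz})
with $r=p+1$ on short intervals.

Inside the forward light cone write $(t,x)=\rho y$, where $\rho:=\sqrt{t^2-|x|^2}$
and $y$ lies on the unit hyperboloid $\HH$.
This is a hyperbolic space with Riemannian measure $dy$, and $dt\,dx=\rho^nd\rho\,dy$. Set
\[
\|w\|_{\rho,a}:=\|w(\rho\,\cdot)\|_{L^a(\HH)}.
\]

\begin{lem}
\label{lem:decay}
Let $0<\delta<n/(n+2)$ and $1/r=1/2-\delta/n$.
If $G$ is supported in the part $\rho\ge1$ of the forward cone, then
\begin{equation}
\label{decay}
\rho^{n/2}\|\E*G\|_{\rho,r}
\le C\int_1^\rho\Big(\frac1\sigma-\frac1\rho\Big)^{-\delta}
\sigma^{n/2}\|G\|_{\sigma,r'}\,d\sigma.
\end{equation}
\end{lem}
{\bf Proof.}
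We have $\K=\partial_\rho^2+n\rho^{-1}\partial_\rho-\rho^{-2}\Delta_\HH+1$.
So $\phi:=\rho^{n/2}\E*G$ solves
\[
\phi_{\rho\rho}+\phi+\rho^{-2}\Big(-\Delta_\HH-\frac{n(n-2)}4\Big)\phi=\rho^{n/2}G.
\]
Fix $1\le\sigma<\rho$ and put $\tau:=\rho-\sigma$.
Let $E\psi$ be the value at $\rho$ of the solution of the homogeneous equation
with data $(0,\psi)$ at $\sigma$.
By Duhamel's formula it suffices to show that
$\|E\|_{L^{r'}\to L^r}\le C(\rho\sigma/\tau)^\delta$.

Since $-\Delta_\HH\ge(n-1)^2/4$, the operator in parentheses is comparable to $-\Delta_\HH$.
The energy therefore decreases in $\rho$, and
\begin{equation}
\label{energy}
\|E\psi\|_2+\rho^{-1}\|\nabla E\psi\|_2\le C\|\psi\|_2.
\end{equation}
For $\nu\ge1$, let $B_\nu$ be convolution on $\HH$ with a nonnegative radial bump
of radius $1/\nu$ and mass one. It commutes with $E$. Put $S_\nu:=B_\nu^2$.
Then $\|(1-S_\nu)\phi\|_2\le C\nu^{-1}\|\nabla\phi\|_2$.
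We claim that
\begin{equation}
\label{kernel}
\|S_{\lambda\rho}E\|_{L^1\to L^\infty}\le C(\lambda\rho\sigma/\tau)^{n/2}
\qquad(\lambda\ge1).
\end{equation}

Put $\nu=\lambda\rho$, and let $C_0$ be a large constant.
If $\lambda\tau\le C_0$, then $\rho\le C\sigma$.
By (\ref{energy}), the norm of $B_\nu EB_\nu$ is at most $C\nu^n$, and (\ref{kernel}) follows.

Suppose that $\lambda\tau>C_0$. The kernel of $E$ is $(\rho\sigma)^{n/2}e(Q)$, where
\[
Q=\tau^2-2\rho\sigma\{\cosh d(y,y')-1\}
\]
and $\E=e(t^2-|x|^2)$ for $t>0$. The classical formula for $\E$ reads
\[
e(Q)=\pi^{-n/2}\Big(\frac d{dQ}\Big)^{n/2}\sin\sqrt{Q_+},
\]
with the Riemann--Liouville derivative.
For $Q>0$ this equals $c_nQ^{-(n-1)/4}J_{-(n-1)/2}(\sqrt Q)$. We use two consequences:
\begin{itemize}
\item[(a)] $|e(Q)|\le C(Q^{-n/4}+Q^{-(n-1)/2})$ for $Q>0$.
\item[(b)] If $\psi$ is supported in an interval of length $Cl$
and $|\psi^{(k)}|\le C_kl^{-1-k}$ for all $k$, then $|\langle e,\psi\rangle|\le Cl^{-n/2}$.
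\end{itemize}
For (b), move the derivative onto $\psi$ and use $|\sin|\le1$.

We must show that a smooth average of $e(Q)$ over $y$,
in a ball of radius $2/\nu$, is $O((\lambda/\tau)^{n/2})$.
Define $d_0$ by $2\rho\sigma(\cosh d_0-1)=\tau^2/2$.
Then $d_0\ge c\tau/\rho$, so the radius of the ball is much smaller than $\min\{d_0,1\}$.
Let $d_1$ be the distance from its center to $y'$.

If $d_1\le d_0$, then $Q\ge\tau^2/4$ on the ball.
The bound follows from (a) and $1/\tau\le\lambda$.
If $d_1>d_0$, put $l:=\rho\sigma\sinh d_1/\nu$.
After rescaling the ball to unit size, $Q/l$ has gradient bounded below
and all derivatives bounded above.
The average thus has the form $\langle e,\psi\rangle$ with $\psi$ as in (b). Moreover
\[
\rho\sigma\sinh d_0=\frac\tau2\sqrt{2\rho\sigma+\frac{\tau^2}4}\ge c\tau\rho,
\]
so that $l\ge c\tau/\lambda$. This proves (\ref{kernel}).

Finally, write $E=S_\rho E+\sum_\lambda(S_{2\lambda\rho}-S_{\lambda\rho})E$,
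the sum being over $\lambda=1,2,4,\dots$.
By (\ref{energy}), the term with index $\lambda$ has norm $O(1/\lambda)$ on $L^2$.
Interpolation with (\ref{kernel}) bounds its norm from $L^{r'}$ to $L^r$ by
\[
C\lambda^{-1+2\delta/n+\delta}(\rho\sigma/\tau)^\delta.
\]
The first term is treated in the same way, and the series converges because $\delta<n/(n+2)$.
\hfill$\Box$

\section{Proof of Theorem \ref{thm:global}}
\par\quad
By (\ref{identity}) and $\gamma_\mu(p,n)<0$, we can choose $\delta$ with
\begin{equation}
\label{delta}
0\le\frac{(p-1)(n-2p)}{2(p+1)}<\delta<
\min\Big\{\frac{n(p-1)}{2(p+1)},\ \frac{(n+\mu)(p-1)}2-1\Big\}.
\end{equation}
Since $p\le1+4/n$, we have $\delta<n/(n+2)$. Define
\[
\frac1r:=\frac12-\frac\delta n,\qquad r_1:=pr',\qquad
\frac{p-1}{r_2}:=\frac1{r'}-\frac1r.
\]
Then (\ref{delta}) gives $0<n(1/r-1/r_2)<p$, and hence
\begin{equation}
\label{gaps}
0<n\Big(\frac1r-\frac1{r_1}\Big)<p-1,\qquad
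0<n\Big(\frac1{r_1}-\frac1{r_2}\Big)<1.
\end{equation}

Translate time so that the data are given at $t_0:=R_0+3$.
In $\kappa$ and $m$, the factor $1+t$ becomes $1+t-t_0$ for $t\ge t_0$.
Extend it to a smooth positive function comparable to $t$ on $[1,\infty)$.

Let $\Gamma$ denote the boosts $L_i:=x_i\partial_t+t\partial_i$ and the rotations.
Norms containing $\Gamma$ are summed over these fields.
For a Lorentz transformation $\Lambda$, let $|\Lambda|$ be its distance from the identity
in the group, and put $\Delta_\Lambda w:=w\circ\Lambda-w$. Set
\[
[w]_{\rho,a}:=\|w\|_{\rho,a}+\|\nabla_xw\|_{\rho,a}+\|\Gamma w\|_{\rho,a}
+\sup_{0<|\Lambda|\le1}\frac{\|\Delta_\Lambda\Gamma w\|_{\rho,a}}{|\Lambda|^{p-1}}.
\]
All these operations commute with convolution by $\E$.
So (\ref{decay}) also holds with $[\,\cdot\,]$ in place of $\|\cdot\|$.

\begin{lem}
\label{lem:nonlinear}
For $\rho\ge1$ we have $\|w\|_{\rho,r_2}\le C[w]_{\rho,r}$ and
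\[
[\wt F(w)]_{\rho,r'}\le C\rho^{-\mu(p-1)/2}[w]_{\rho,r}^p,\qquad
[mw]_{\rho,r'}\le C\rho^{-2}[w]_{\rho,r}.
\]
\end{lem}
{\bf Proof.}
We drop the index $\rho$ and normalize $[w]_r=1$.
Let $\psi$ be $w$ or $\Gamma w$.
Let $\psi_j$ be the average of $\psi\circ\Lambda$ against a bump of radius $2^{-j}$
and mass one on the Lorentz group. Then
\[
\|\psi-\psi_j\|_r\le C2^{-j(p-1)},\qquad \|\Gamma\psi_j\|_r\le C2^{j(2-p)}.
\]
For the second bound, move $\Gamma$ onto the bump, whose derivative has mean zero.
The fields $\Gamma$ dominate the gradient on $\HH$.
So Sobolev's and H\"older's inequalities give
\[
\|\psi_{j+1}-\psi_j\|_{r_1}\le C2^{j\{n(1/r-1/r_1)-(p-1)\}}.
\]
By (\ref{gaps}) this is summable, and $\|w\|_{r_1}+\|\Gamma w\|_{r_1}\le C$.
A second use of Sobolev's inequality gives $\|w\|_{r_2}\le C$.

We have $|\Gamma^\alpha\kappa|\le C\kappa\le C\rho^{-\mu/2}$ and
\[
\Gamma\wt F(w)=F'(\kappa w)\Gamma w+\frac{\Gamma\kappa}\kappa\{F'(\kappa w)w-\wt F(w)\}.
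\]
Let $S$ be the sum of $|w|+|\Gamma w|$ and its composition with $\Lambda$.
Put $D:=|\Delta_\Lambda w|+|\Lambda|S$. Then (\ref{order}) yields
\[
|\Delta_\Lambda\Gamma\wt F(w)|
\le C\kappa^{p-1}\left(|w|^{p-1}|\Delta_\Lambda\Gamma w|+D^{p-1}S\right).
\]
Here $\|S\|_{r_1}\le C$ and $\|D\|_{r_1}\le C|\Lambda|$.
By H\"older's inequality, the right side has $L^{r'}$ norm
at most $C\rho^{-\mu(p-1)/2}|\Lambda|^{p-1}$.
The other terms of $[\wt F(w)]_{r'}$ are estimated by $\|w\|_{r_2}^{p-1}[w]_r$ in the same way.

The last assertion follows from $|\Gamma^\alpha m|\le Ct^{-2}$
and $\|t^{-2}\|_{\rho,n/(2\delta)}=C\rho^{-2}$.
This norm is finite because $n/\delta>n-1$.
\hfill$\Box$

\medskip
The next lemma deals with the cut at the initial time.
\begin{lem}
\label{lem:initial}
Let $h$ be supported in $\{|x|\le t-1,\ t\le t_0+2\}$, and put $z:=\E*(1_{t\ge t_0}h)$.
For $k=1,2$,
\[
\|\nabla_xz\|_{\rho,r}+\sum_{|\alpha|\le k}\|\Gamma^\alpha z\|_{\rho,r}
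\le C\rho^{-n/2}\|h\|_{H^k(\R^{1+n})}.
\]
If $h$ is supported in $\{|x|\le t-2,\ t\le t_0+1\}$,
then $[z]_{\rho,r}\le C\rho^{-n/2}\|h\|_{C^{1,p-1}}$.
\end{lem}
{\bf Proof.}
Let $v$ be $\nabla_xz$ or $\Gamma^\alpha z$.
Since $z=z_t=0$ at $t=t_0$, the function $v$ is the extension by zero
of its restriction to $t>t_0$.
There it solves a Klein--Gordon equation.
By the trace theorem, its initial energy and the $L^2$ norm of its source
are bounded in terms of $\|h\|_{H^k}$.

In $t\le t_0+3$ the hyperboloids with $\rho\ge1$ are uniformly spacelike.
The energy inequality bounds $v$ and its first derivatives in $L^2$ on these pieces,
and Sobolev's inequality bounds $v$ in $L^r$.
Let $\zeta(t)$ rise from $0$ to $1$ on $[t_0+2,t_0+3]$.
Then $\zeta v=\E*(2\zeta'v_t+\zeta''v)$, and Lemma \ref{lem:decay} gives the first assertion.

For the second, mollify $h$ at scale $|\Lambda|/4$. This gives $h=h_1+h_2$ with
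\[
\|h_1\|_{H^1}+|\Lambda|\,\|h_2\|_{H^2}\le C|\Lambda|^{p-1}\|h\|_{C^{1,p-1}}.
\]
Apply the first assertion with $k=1$ to $h_1$ and with $k=2$ to $h_2$.
\hfill$\Box$

\medskip
Define
\[
\|w\|_X:=\sup_{\rho\ge1}e^{K/\rho}\rho^{n/2}[w]_{\rho,r},
\]
and let $\|w\|_Y$ be the same expression with $\|w\|_{\rho,r}$.
By the upper bound in (\ref{delta}),
\[
\int_1^\rho\Big(\frac1\sigma-\frac1\rho\Big)^{-\delta}\sigma^{-(n+\mu)(p-1)/2}d\sigma\le C.
\]
Also
\[
\int_1^\rho\Big(\frac1\sigma-\frac1\rho\Big)^{-\delta}
e^{K/\rho-K/\sigma}\frac{d\sigma}{\sigma^2}\le CK^{\delta-1}.
\]
Fix $K$ large. Then Lemmas \ref{lem:decay} and \ref{lem:nonlinear} give
\begin{equation}
\label{contraction}
\begin{array}{l}
\|\E*(mw)\|_X\le\frac14\|w\|_X,\qquad \|\E*(mw)\|_Y\le\frac14\|w\|_Y,\\[3pt]
\|\E*\wt F(w)\|_X\le C\|w\|_X^p,\\[3pt]
\|\E*(\wt F(w_1)-\wt F(w_2))\|_Y\le C(\|w_1\|_X+\|w_2\|_X)^{p-1}\|w_1-w_2\|_Y.
\end{array}
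\end{equation}

Let $w^0$ be the free wave with the data of $w$, multiplied by a cutoff in time
which is $0$ for $t\le t_0-1/2$ and $1$ for $t\ge t_0$.
Since $\K w^0\in C_0^\infty$, Lemma \ref{lem:decay} gives $\|w^0\|_X\le C\e$.
Put $G(w):=\wt F(w)-mw$.
We look for $w=w^0+z$ with $z$ supported in $\{t\ge t_0,\ |x|\le t-3\}$.
The equation becomes
\begin{equation}
\label{fixed}
z=z^1+\E*\{G(w^0+z)-G(w^0)\},\qquad z^1:=\E*(1_{t\ge t_0}G(w^0)).
\end{equation}
Let $\chi(t)$ rise from $0$ to $1$ on $[t_0,t_0+1]$.
Apply (\ref{decay}) and Lemma \ref{lem:nonlinear} to $\chi G(w^0)$,
and Lemma \ref{lem:initial} to $(1-\chi)G(w^0)$.
This gives $\|z^1\|_X\le C_1\e$.

By (\ref{contraction}), for small $\e$ the right side of (\ref{fixed})
maps the ball $\|z\|_X\le2C_1\e$ into itself and is a contraction in $Y$.
The ball is closed in $Y$ by weak lower semicontinuity.
Hence (\ref{fixed}) has a solution.

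On bounded time intervals, $G(w)$ and $\nabla_xG(w)$ belong to $L^{r'}$.
By (\ref{strichartz}), $w$ is an energy solution.
To prove scattering, let $v$ be a free wave of unit energy.
By the energy identity, its restriction to each hyperboloid,
regarded as a function of $x$, is bounded in $H^1(\R^n)$.
Since $\rho^ndy\le dx$ there, we get $\|v\|_{\rho,r}\le C\rho^{\delta-n/2}$. Thus
\[
\iint_{t>T}(|G|+|\nabla_xG|)|v|\,dt\,dx
\le C\int_1^\infty\rho^{n/2+\delta}
\big\|1_{t>T}(|G|+|\nabla_xG|)\big\|_{\rho,r'}d\rho,
\]
where $G=G(w)$. The integrand is $O(\rho^{\delta-(n+\mu)(p-1)/2}+\rho^{\delta-2})$.
So the right side tends to zero as $T\to\infty$, by dominated convergence.
By duality, $\int^\infty e^{\pm it\sqrt{1-\Delta}}G\,dt$ converges in $L^2(\R^n)$.
Therefore the solution scatters.
\hfill$\Box$

\section{A criterion for blow-up}
\par\quad
From now on we write $t$ for $1+t$, so that the data are given at $t=1$.
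They will be supported in $|x|\le1$. Put
\[
\LL:=\partial_t^2-\Delta+\frac\mu t\partial_t+1,\qquad A_*:=\frac2{p-1}-\mu.
\]
A complex unknown counts as two real ones.
For complex $v_1,\dots,v_M$ and real $z$, all with zero data, consider
\begin{equation}
\label{chain}
\LL v_1=h,\qquad \LL v_{j+1}=|v_j|^{p-1}v_j\quad(1\le j<M),\qquad \LL z=|v_M|^p+|z|^p.
\end{equation}
The right sides other than $h$ are of power type.

\begin{lem}
\label{lem:chain}
Let $n/2<A<A_*$. There is an $M$ with the following property.
Let $0\ne\psi\in C_0^\infty(\R^n)$, let $R\to\infty$ along a sequence, and let $b=b_R\ge R^{-A}$.
Let $\Theta_R(t,x)$ be smooth with values in $[0,1]$.
On the support of $\psi(x/R)$, assume that $\Theta_R=0$ for $t\le R/2$
and $\Theta_R=1$ for $t\ge3R/2$. Suppose that $h=h_R$ satisfies
\begin{equation}
\label{source}
\Big\|t^{\mu/2}h-1_{t\le2R}\,\K\big(b\,\psi(x/R)\Theta_Re^{it}\big)\Big\|_{L^1(1,R^2;L^2)}
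=o(bR^{n/2}).
\end{equation}
Then, for large $R$, (\ref{chain}) has no energy solution on $1\le t\le R^2$.
\end{lem}
{\bf Proof.}
Put $b_1:=b$ and $b_{j+1}:=R^{2-\mu(p-1)}b_j^p$.
Then $b_j\ge R^{-A_j}$ with $A_j=A_*-p^{j-1}(A_*-A)$.
Choose $M$ so that $A_M<-\mu-1$.
Suppose that solutions exist along a subsequence. Write
\[
t^{\mu/2}v_j=b_je^{it}V_j^R(s,\xi),\qquad s=t/R^2,\quad \xi=x/R.
\]
Let $r=p+1$ and $2/\ell=n(1/2-1/r)$.
We shall show that $V_j^R$ converges to a nonzero limit $V_j$ in $Z:=L^\ell(0,1;L^r)$.
The basic identity is
\begin{equation}
\label{schroedinger}
\K(e^{it}V)=R^{-2}e^{it}\left(2iV_s-\Delta_\xi V+R^{-2}V_{ss}\right).
\end{equation}

Let $V_1$ solve $2iV_s=\Delta V$ with $V(0)=\psi$.
Compare $t^{\mu/2}v_1$ with the function which equals $b\psi(x/R)\Theta_Re^{it}$ for $t\le2R$
and $be^{it}V_1(s-2/R,\xi)$ for $t\ge2R$.
By (\ref{source}) and (\ref{schroedinger}), the difference solves the equation for $\K+m$
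with a source of norm $o(bR^{n/2})$ in $L^1L^2$.
Its time derivative jumps at $t=2R$ by $O(bR^{n/2-2})$ in $L^2$.
The change of variables divides the $L^\ell L^r$ norm by $R^{n/2}$.
So (\ref{strichartz}) gives $V_1^R\to V_1$ in $Z$.

For $\Phi\in Z':=L^{\ell'}(0,1;L^{r'})$, let $e^{it}T_R\Phi$ be the solution of
$(\K+m)w=R^{-2}e^{it}\Phi$ with zero data.
By (\ref{strichartz}) and scaling, the operators $T_R:Z'\to Z$ are uniformly bounded.
Let $T\Phi$ solve $2iV_s-\Delta V=\Phi$ with $V(0)=0$.
If $\Phi\in C_0^\infty((0,1)\times\R^n)$,
then (\ref{schroedinger}) and (\ref{strichartz}) show that $T_R\Phi\to T\Phi$ in $Z$.
By density this holds for all $\Phi\in Z'$.

By the choice of $b_j$,
\[
V_{j+1}^R=T_R\left(s^{-\mu(p-1)/2}|V_j^R|^{p-1}V_j^R\right).
\]
The inequality $A_*>n/2$ is equivalent to
\[
\frac{\mu(p-1)}2<1-\frac{n(p-1)}4=\frac1{\ell'}-\frac p\ell.
\]
Hence $V\mapsto s^{-\mu(p-1)/2}|V|^{p-1}V$ is continuous from $Z$ to $Z'$.
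By induction, $V_j^R\to V_j$ for every $j$, and
\[
(2i\partial_s-\Delta)V_{j+1}=s^{-\mu(p-1)/2}|V_j|^{p-1}V_j.
\]
Since $V_1\ne0$, no $V_j$ vanishes identically.
As $b_MR^{-\mu}\to\infty$, there are unit cubes, at distance at least $2$
from $t=1$ and $t=R^2$, on which the integral of $|v_M|^p$ tends to infinity.

Let $\eta\ge0$ be a translate of a fixed cutoff, equal to one on such a cube,
and let $k\ge2p'$ be an integer.
Test the last equation of (\ref{chain}) with $\eta^k$. Young's inequality gives
\[
\iint(|v_M|^p+|z|^p)\eta^k\le C\iint|z|\eta^{k-2}\le\iint|z|^p\eta^k+C.
\]
This is a contradiction.
\hfill$\Box$

\section{Proof of Theorem \ref{thm:blowup}}
\par\quad
We add to (\ref{chain}) some components $U$ with $\LL U=0$,
and take $h=H(U)$ for a suitable function $H$.

Put $\omega:=t/\rho$ in $|x|<t$.
A real radial solution of $\LL\phi=0$, with smooth data supported in $|x|\le1$, satisfies
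\begin{equation}
\label{expansion}
\phi=t^{-(n+\mu)/2}\Big\{\mbox{Re}\big(e^{i\rho}(W(\omega)+t^{-1}W_1(\omega))\big)
+O(t^{-2})\Big\}
\end{equation}
uniformly in $|x|<t$.
The functions $W,W_1$ are bounded, smooth on $(1,\infty)$ and rapidly decreasing.
Up to a nonvanishing factor, $W(\omega)$ is the limiting coefficient of $e^{it\omega}$
in $t^{\mu/2}\hat\phi(t,\xi)$ at $1+|\xi|^2=\omega^2$.
For $\mu=0$ this is the stationary phase expansion in H\"ormander \cite[Theorem 7.2.5]{H}.
It holds for all Schwartz data and may be differentiated.
For $\mu>0$, the equation for $\hat\phi$ is a Bessel equation.
Hankel's expansion gives $t^{\mu/2}\phi=\sum_{j<k}t^{-j}w_j+O(t^{-k})$ for every $k$,
where the $w_j$ are free waves with Schwartz data.
The case $\mu=0$ then applies to each term.

Take a real radial $g_0\in C_0^\infty(|x|<1)$ whose Fourier transform
does not vanish on $|\xi|=\sqrt3$.
Let $\phi',\phi''$ solve $\LL\phi=0$ with data $(g_0,0)$ and $(0,g_0)$.
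Their coefficients $W',W''$ are linearly independent over $\R$
for $\omega$ in an open interval $J\ni2$. Put
\[
U:=(\phi',\phi'',(1-\Delta)\phi',(1-\Delta)\phi'').
\]
The leading coefficient of $U$ is $(W',W'',\omega^2W',\omega^2W'')$.

On an open set $O\subset\R^4$, define a smooth map
$\pi=(\sigma_*,\omega_*,\theta_*)$ onto $(0,\infty)\times J\times\R/2\pi{\bf Z}$ by
\[
\omega_*^2=\frac{|(y_3,y_4)|}{|(y_1,y_2)|},\qquad
(y_1,y_2)=\sigma_*^{-(n+\mu)/2}\,\mbox{Re}\big(e^{i\theta_*}(W',W'')(\omega_*)\big).
\]
Here $O$ is the set where $(y_1,y_2)\ne0$ and $\omega_*\in J$.
Preimages of compact sets under $\pi$ are compact.
Put $\sigma:=t/R$ and $U_R:=R^{(n+\mu)/2}U$. By (\ref{expansion}),
\[
\pi(U_R)=(\sigma,\omega,\rho)+O(R^{-1}),\qquad
\sigma_*(U_R)=\sigma+R^{-1}\vartheta(\sigma,\omega,\rho)+O(R^{-2}),
\]
uniformly for $(\sigma,\omega)$ in compact subsets of $(0,\infty)\times J$.
The function $\vartheta$ is smooth, real and $2\pi$-periodic in its last variable.
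On such sets we can therefore read off the time from $U_R$:
\begin{equation}
\label{clock}
t=R\sigma_*(U_R)-\vartheta(\pi(U_R))+O(R^{-1}).
\end{equation}

Let $\psi\ne0$ be radial and supported near the sphere of radius $\sqrt3/2$.
Let $\Theta(\sigma)$ rise from $0$ to $1$ in a small neighborhood of $\sigma=1$.
If both neighborhoods are small enough, then
\[
k(\sigma,\omega):=2i\sigma^{-\mu/2}\psi(x/R)\Theta'(\sigma)
\]
is a function in $C_0^\infty((0,\infty)\times J)$, independent of $R$. Define
\[
H_R(y):=k(\sigma_*,\omega_*)\exp\{i(R\sigma_*-\vartheta\circ\pi)\}.
\]
This function is supported in a fixed compact subset of $O$, and $|\nabla^jH_R|\le C_jR^j$.

Fix $\eta>0$. Suppose that $t\ge\eta R$ and $U_R\in\mbox{supp}\,H_R$.
The leading term of $U_R$ differs from $U_R$ by $O(R^{-1})$,
so it lies in a fixed compact subset of $O$ for large $R$.
The value of $\pi$ at this leading term is $(\sigma,\omega,\rho)$.
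Hence $(\sigma,\omega)$ lies in a compact subset of $(0,\infty)\times J$,
and (\ref{clock}) applies.
Thus, on $t\ge\eta R$, we have $H_R(U_R)=k(\sigma,\omega)e^{it}+O(R^{-1})$,
and $H_R(U_R)=0$ for $t\ge2R$.
On $t\le\eta R$ we only use $|H_R|\le C$ and $|x|\le t$.
Since $\eta$ is arbitrary,
\[
\big\|\sigma^{\mu/2}\{H_R(U_R)-k(\sigma,\omega)e^{it}\}\big\|_{L^1L^2}=o(R^{1+n/2}).
\]
On the other hand,
\[
\K\big(\psi(x/R)\Theta(t/R)e^{it}\big)=R^{-1}\sigma^{\mu/2}k(\sigma,\omega)e^{it}+O(R^{-2}).
\]

Now put $\e:=R^{-2/\beta}$, $a:=\e R^{-(n+\mu)/2}$ and
\[
H^R(y):=(a/R)^pH_R(y/a).
\]
The last two estimates show that $h=H^R(\e U)$ satisfies (\ref{source}) with
\[
b=R^{1+\mu/2}(a/R)^p=R^{-A},\qquad
A=\frac{(n+\mu)p}2+p-1-\frac\mu2+\frac{2p}\beta.
\]
Clearly $A>n/2$, and a computation gives
\[
A_*-A=\frac{\gamma_\mu(p,n)}{2(p-1)}-\frac{2p}\beta>0.
\]
Moreover $|\nabla H^R|\le C(a/R)^{p-1}$ and $|\nabla^2H^R|\le C(a/R)^{p-2}$.
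So $H^R$ satisfies the inequality in (\ref{order}) uniformly in $R$.
It is supported in an annulus $ca\le|y|\le Ca$.

Choose a sequence $R_k\to\infty$, with corresponding numbers $\e_k,a_k,b_k$.
Let it increase so rapidly that the annuli are disjoint and
\[
\e_{k+1}\sup|U|<ca_k,\qquad a_{k+1}^pR_k^{n+\mu+2}\le b_k.
\]
Then $H:=\sum_kH^{R_k}$ satisfies (\ref{order}).
In $H(\e_kU)$, the terms with index less than $k$ vanish.
Those with index greater than $k$ contribute $O(b_k)$ to the left side of (\ref{source}).
So $h=H(\e_kU)$ satisfies (\ref{source}) with $R=R_k$.

Consider the system formed by $\LL y=0$, with $y\in\R^4$, and (\ref{chain}) with $h=H(y)$.
Give $y$ the data of $\e_kU$, and the other components zero data.
By Lemma \ref{lem:chain}, $T\le R_k^2=\e_k^{-\beta}$ for all large $k$.
\hfill$\Box$

\section{Proof of Theorem \ref{thm:power}}
\par\quad
Throughout this section $\mu=0$.

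\subsection*{The case $n=4$}
We use an integration by parts of the type found in \cite{KP}.
Let $\phi\in C_0^\infty$ be real, let $\Gamma$ be a divergence-free vector field,
and let $1<a\le2$. Since $p>3/2$, we have $q:=(p-2)a>-1$. Hence
\[
\int|\phi|^q|\Gamma\phi|^{2a}
=\frac1{q+1}\int\Gamma(|\phi|^q\phi)\,|\Gamma\phi|^{2a-2}\Gamma\phi
\le C\int|\phi|^{q+1}|\Gamma\phi|^{2a-2}|\Gamma^2\phi|.
\]
This is justified by first replacing $|\phi|^q$ with $(\phi^2+\eta)^{q/2}$.
H\"older's inequality gives
\[
\big\||\phi|^{p-2}|\Gamma\phi|^2\big\|_a\le C\big\||\phi|^{p-1}\Gamma^2\phi\big\|_a.
\]
For a term $G(Bw)$ of $F$ we have $|G''(Bw)|\le C|Bw|^{p-2}$.
Since $p\le2$, this is at most $C|\phi|^{p-2}$ for each component $\phi$ of $Bw$.
Summing over the components and over the fields, we obtain
\begin{equation}
\label{second}
\sum_{|\alpha|=2}\|\Gamma^\alpha F(w)\|_a
\le C\sum_{|\alpha|=2}\big\||w|^{p-1}\Gamma^\alpha w\big\|_a.
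\end{equation}

Now repeat Section 4 with two changes.
Replace the last term of $[w]_{\rho,a}$ by $\sum_{|\alpha|=2}\|\Gamma^\alpha w\|_{\rho,a}$,
and replace the lower bound in (\ref{delta}) by $0$.
A choice of $\delta$ is possible because $p>p_F(4)$.
We have $0<4(1/r-1/r_2)<2$, so Sobolev's inequality gives $\|w\|_{\rho,r_2}\le C[w]_{\rho,r}$.
By (\ref{second}) with $a=r'$ and by approximation, Lemma \ref{lem:nonlinear} remains true.
By (\ref{second}) with $a=2$ and the coordinate fields on $\R^{1+4}$,
the function $(1-\chi)F(w^0)$ is $O(\e)$ in $H^2$.
So the first assertion of Lemma \ref{lem:initial} gives $\|z^1\|_X\le C\e$.
The rest of the proof is unchanged.
\hfill$\Box$

\subsection*{The case $n\ge5$}
Here the standing wave is produced in a layer of unit thickness around the cone $\omega=2$.
On this cone $t=2\rho$, so the second harmonic of a free wave has the required phase.
Put
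\[
P:=\partial_t^2+4,\qquad Z:=1-\frac i2\partial_t,\qquad
d:=\frac{\sqrt3}2t-|x|,\qquad\sigma:=\frac tR.
\]
For bounded $d$ we have
\begin{equation}
\label{layer}
4-\omega^2=\frac{16\sqrt3\,d}t+O(t^{-2}),\qquad t=2\rho-2\sqrt3\,d+O(t^{-1}).
\end{equation}

Take a real radial free wave $\phi_0$ with smooth data supported in $|x|\le1$,
and put $\phi:=2\partial_t\Delta\phi_0$.
We may assume that the coefficient $W$ of $\phi$ in (\ref{expansion}) satisfies $W(2)=1$.
Indeed, $\partial_t$ multiplies $W$ by $i\omega$,
so any nonzero value can be normalized by a real combination of $\phi_0$ and $\partial_t\phi_0$.
Let $U=(y_0,y_1,y_2,y_3)$, where
\[
y_0:=R^{-1}Z\phi,\qquad y_1:=ZP\phi,\qquad y_2:=ZP^2\phi.
\]
The vector $y_3$ lists the functions $PL_i\partial_i\partial_t^j\phi_0$
and $\partial P\partial_i\partial_t^j\phi_0$, where $1\le i\le n$, $j=0,1$,
and $\partial$ is any coordinate derivative.
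All components of $U$ are free waves, and their data are bounded in $C_0^\infty$ for $R\ge1$.
Since $PL_i-L_iP=2\partial_t\partial_i$, we have everywhere
\begin{equation}
\label{commutator}
R|y_0|=|Z\phi|\le Ct|y_3|.
\end{equation}

Next we use $\rho_t=\omega$ and $\omega_t=\omega(1-\omega^2)/t$, which give
\[
P(e^{i\rho}a)=e^{i\rho}\{(4-\omega^2)a+i(2\omega a_t+\omega_ta)+a_{tt}\}.
\]
Apply this to the expansion (\ref{expansion}), which also holds for non-radial waves
with coefficients depending on $x/t$.
On any region $t\ge cR$, $|\omega-2|\le C/R$, we find
\begin{equation}
\label{ratios}
\begin{array}{l}
y_0=R^{-1}t^{-n/2}\{e^{i\rho}+O(R^{-1})\},\qquad |y_3|\le C'|y_0|,\\[3pt]
y_1/y_0=R(4-\omega^2)+(c_1+c_2\bar y_0/y_0)/\sigma+O(R^{-1}),\\[3pt]
y_2/y_0=96i/\sigma+O(R^{-1}),
\end{array}
\end{equation}
with complex constants $c_1,c_2$.
The last line comes from the term $2i\omega\,\partial_t(4-\omega^2)=-4i\omega^2\omega_t$
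at $\omega=2$. Accordingly, define functions of $y$, homogeneous of degree zero, by
\[
\frac{96}{\sigma_*}:=\mbox{Im}\frac{y_2}{y_0},\qquad
16\sqrt3\,d_*:=\mbox{Re}\Big(\sigma_*\frac{y_1}{y_0}-c_1-c_2\frac{\bar y_0}{y_0}\Big).
\]
By (\ref{layer}) and (\ref{ratios}), $(\sigma_*,d_*)(U)=(\sigma,d)+O(R^{-1})$
for $(\sigma,d)$ in compact subsets of $(0,\infty)\times\R$.

Let $\Theta(d)$ rise from $0$ to $1$ on $[0,1]$.
Let $0\ne\psi_0\in C_0^\infty(1,5/4)$ and put $\psi(x):=\psi_0(2|x|/\sqrt3)$. Define
\[
k(\sigma,d):=\sigma^{np/2}\psi_0(\sigma)
\Big(-\frac14\Theta''(d)+i\sqrt3\,\Theta'(d)\Big)e^{-2\sqrt3\,id},
\]
\[
H(y):=|y_0|^{p-2}y_0^2\;k(\sigma_*,d_*)\,\chi\big(|(y_1,y_2,y_3)|/|y_0|\big).
\]
The cutoff $\chi\in C_0^\infty(\R)$ equals one on an interval so large that
the last factor is one at $U$ whenever $1/2\le\sigma\le2$ and $|d|\le2$.
This is possible by (\ref{ratios}).
The function $H$ is independent of $R$, homogeneous of degree $p$, and smooth for $y\ne0$.

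Let us locate the points where $H(U)\ne0$.
There $|y_1|+|y_3|\le C|y_0|$, so (\ref{commutator}) forces $t\ge cR$.
Then (\ref{expansion}) and $|y_1|\le C|y_0|$ give $|4-\omega^2||W(\omega)|\le C/R$.
There are two cases.

If $\omega$ lies outside a fixed small neighborhood of $2$,
then $\omega|W|\le C/R$, and so $|y_0|\le CR^{-2}t^{-n/2}$.
Put $b_0:=R^{-(n+2)p/2}$.
Since $p\ge p_F(n)$, the $L^1(1,R^2;L^2)$ norm of $H(U)$ over these points is at most
\[
CR^{-2p}\int_{cR}^{R^2}t^{-n(p-1)/2}dt\le Cb_0R^{n/2}R^{1-p}\log R=o(b_0R^{n/2}).
\]

Otherwise $|\omega-2|\le C/R$, and (\ref{ratios}) applies.
Since $\sigma_*\in(1,5/4)$, its last line forces $1/2\le\sigma\le3/2$.
Hence $d$ is bounded. On this layer, (\ref{layer}) and (\ref{ratios}) give
\[
H(U)=b_0\,\psi_0(\sigma)\Big(-\frac14\Theta''(d)+i\sqrt3\,\Theta'(d)\Big)e^{it}+O(b_0/R).
\]
The main term equals $\K(b_0\psi(x/R)\Theta(d)e^{it})$,
up to errors $O(b_0/R)$ on the layer and $O(b_0/R^2)$ on $|x|\le CR$.
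On $t\le2R$, all these errors have norm $O(b_0R^{(n-1)/2})$ in $L^1L^2$.

By homogeneity, $h=H(\e U)$ therefore satisfies (\ref{source})
with $\Theta_R=\Theta(d)$ and $b=\e^pb_0$.
Our assumption says that $(n+2)p/2<2/(p-1)=A_*$.
Put $\e=R^{-\eta}$, with $\eta>0$ so small that $A:=(n+2)p/2+p\eta<A_*$.
Consider the system formed by $\K y=0$ and (\ref{chain}) with $h=H(y)$.
It is of power type and independent of $\e$.
Give $y$ the data of $\e U$, and the other components zero data.
Lemma \ref{lem:chain} applies along every sequence $\e\to0$.
Hence there is no global energy solution when $\e$ is small.
\hfill$\Box$

\end{document}
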